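# Real Hénon maps of maximal entropy: every degree and every Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a degree d ≥ 2, a Jacobian b ≠ 0 and the sign of the leading coefficient. We prove that the real Hénon maps of entropy log d form a closed orthant of dimension d−1. The squared lengths of d−1 gaps in the projection of the Julia set are global analytic coordinates. The interior consists of hyperbolic horseshoes, and each wall corresponds to one orbit of quadratic tangencies. This answers a 1993 question of Bedford, Lyubich and Smillie for Hénon maps of every degree, and hence for all polynomial diffeomorphisms of prime dynamical degree. The quadratic case was known through a computer-assisted proof. No computer is used here.

## 1. Introduction

A real Hénon map of degree d ≥ 2 is a map

$$f(x,y)=(y,\;p(y)-bx),\qquad p\in\mathbb R[y],\quad \deg p=d,\quad b\in\mathbb R\setminus\{0\}.$$

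Let K ⊂ ℂ² be the set of points with bounded orbit. The entropy of f on ℝ² is at most log d [FM]. We call f **maximal** if equality holds. We call f a **horseshoe** if K ⊂ ℝ², K is hyperbolic, and f|K is conjugate to the full d-shift.

Limits of horseshoes are maximal. Bedford, Lyubich and Smillie [BLS, §10] asked whether there are any other polynomial diffeomorphisms of maximal entropy.

### Previous results

- Horseshoes exist in every degree [DN, FM].
- Bedford and Smillie [BS1] proved that a maximal map is either hyperbolic or has a quadratic tangency. This does not say whether the tangency can be removed without losing entropy, or whether the hyperbolic maps are horseshoes.
- For p = y² − a and small |b|, they proved in [BS2] that the maximal maps form a half-line a ≥ a(b). These maps are horseshoes for a > a(b), and the tangency at a(b) unfolds generically.
- Arai and Ishii [AI] extended the half-line description to all b ≠ 0, with computer assistance. Arai, Ishii and Takahasi [AIT] obtained further properties of a(b) by the same method.

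To my knowledge, the question was open in every degree d ≥ 3. In those degrees several tangencies can occur at once, and one must remove all of them simultaneously.

### The new result

Fix d, b and a sign. Let

$$\mathcal P=\{\pm x^d+a_{d-2}x^{d-2}+\dots+a_0\}\cong\mathbb R^{d-1}.$$

Every real Hénon map is affinely conjugate to one of this form. Let M ⊂ 𝒫 be the set of p for which f is maximal.

To each maximal map we attach, in §3, points

$$z_1^-\le z_1^+<z_2^-\le z_2^+<\dots<z_{d-1}^-\le z_{d-1}^+$$

of the projection of K to the x-axis. The open intervals $(z_j^-,z_j^+)$ miss this projection. Put $h_j=(z_j^+-z_j^-)^2$.

**Theorem.** *Let d ≥ 2 and b ≠ 0.*

1. *The map $H=(h_1,\dots,h_{d-1})$ is a homeomorphism from M onto $[0,\infty)^{d-1}$.*
2. *Near each point of M, the map H extends to a real-analytic coordinate system on 𝒫, depending analytically on b. In these coordinates $M=\{h_1\ge0,\dots,h_{d-1}\ge0\}$.*
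3. *A maximal map is a horseshoe if and only if every $h_j$ is positive.*
4. *For a maximal map, the stable and unstable manifolds of periodic points have one orbit of tangency for each j with $h_j=0$, and no other tangencies. These tangencies are quadratic and involve periodic points of period at most two. The $h_j$ are their splitting parameters, so they unfold generically and independently.*

**Corollary A.** *In every degree and for every Jacobian, M is the closure of the horseshoe locus in 𝒫, and that locus is an open cell. Every polynomial diffeomorphism of ℝ² with prime dynamical degree d and entropy log d is polynomially conjugate to a limit of horseshoes.*

**Corollary B.** *For every d, b and sign, exactly one map in M has d−1 orbits of tangency.*

This map is a two-dimensional analogue of the Chebyshev polynomial. For d = 2, the Theorem gives a computer-free proof of the half-line description of [AI].

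Compositions of two or more Hénon maps are not covered. The estimates in §4 use the fact that the same polynomial acts at every step.

### Method

We treat orbits as solutions of a recurrence, as in the anti-integrable method [AA]. There are three main steps.

1. If a fold of p is too shallow, a fixed point theorem on a product of half-planes produces a non-real bounded orbit. This gives a priori control of *every* maximal map (§4).
2. The outermost stable and unstable leaves then serve as barriers, and maximality reduces to d−1 inequalities (§5).
3. The derivative of H has the form Id − T, where T is a nonnegative matrix of spectral radius less than one (§7). Deducing transversality from a spectral radius bound follows the one-dimensional work in [T, LSS].

## 2. Preliminaries

It is convenient to allow two coefficients α, β ∈ ℝ∖{0}. Orbits of $f(x,y)=(y,(p(y)-\beta x)/\alpha)$ correspond to solutions of

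$$p(x_n)=\alpha x_{n+1}+\beta x_{n-1}.\tag{E}$$

Write A = |α|, B = |β| and S = A + B. The following operations preserve maximality:

- a real affine change of variable, which replaces p by $(p(sx+e)-(\alpha+\beta)e)/s$;
- multiplication of (E) by a nonzero constant;
- time reversal, which exchanges α and β.

We use four published results.

**(F1)** [FM] The map $f^N$ has $d^N$ fixed points in ℂ², counted with multiplicity.

**(F2)** [BLS] The map f is maximal if and only if K ⊂ ℝ², and also if and only if all periodic points are real. In that case saddle points are dense in K. For any two saddles, the unstable manifold of the first meets the stable manifold of the second transversally at some point.

**(F3)** [BS1, Theorems 1 and 2] If f is maximal, all periodic points are saddles, so $f^N$ has $d^N$ distinct real fixed points. If moreover K is not hyperbolic, then some stable and unstable manifolds of periodic points are tangent.

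**(F4)** [BS2, Theorem 1.2] Suppose p = x² − a, α = 1, 0 < |β| ≤ 1, and f is maximal. Then a exceeds both $2+\frac74\beta+\frac5{16}\beta^2$ and $2-\frac{13}8\beta-\frac7{64}\beta^2$. In particular a > 2 + |β|.

### Polynomials with real roots

Suppose p has d simple real roots $r_1<\dots<r_d$. Let $c_j\in(r_j,r_{j+1})$ be its critical points, and let $\varepsilon_j=\operatorname{sign}p(c_j)$. Thus $\varepsilon_j=+1$ exactly at the local maxima.

For σ = ±, let $s_\sigma$ be the sign of p near σ∞. Put

$$c_+=c_{d-1},\quad c_-=c_1,\quad \gamma_\sigma=\sigma c_\sigma,\quad m_\sigma=|p(c_\sigma)|,\quad P_\sigma(y)=s_\sigma p(\sigma y).$$

Then $P_\sigma$ is an increasing convex bijection from $[\gamma_\sigma,\infty)$ to $[-m_\sigma,\infty)$. We also need the signs

$$\sigma'=\operatorname{sign}(s_\sigma\alpha),\quad \sigma''=\operatorname{sign}(s_\sigma\beta),\quad j'=\operatorname{sign}(\varepsilon_j\alpha),\quad j''=\operatorname{sign}(\varepsilon_j\beta).$$

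If $c_j=c_\sigma$, then $\varepsilon_j=-s_\sigma$, so j′ = −σ′ and j″ = −σ″.

**Lemma 1.**

(a) *The component $\Delta_j$ of $\{\operatorname{Re}\varepsilon_jp>0\}$ containing $c_j$ meets ℝ in $(r_j,r_{j+1})$, and p has degree two on it. On $\{\operatorname{Re}\varepsilon_j\zeta>|p(c_j)|\}$ there is an inverse branch $\psi_j$ of p with values in the open upper half-plane.*

(b) *If each of Π and Π′ is the closed upper or lower half-plane, there is a continuous inverse branch of p from Π to Π′.*

(c) *The branch $\zeta\mapsto\sigma P_\sigma^{-1}(s_\sigma\zeta)$ extends to an inverse branch $\varphi_\sigma$ on the plane slit along $\{s_\sigma\zeta\le-m_\sigma\}$. It satisfies $\sigma\operatorname{Re}\varphi_\sigma>\gamma_\sigma$, and*

$$\sigma\operatorname{Re}\varphi_\sigma(\zeta)\ge P_\sigma^{-1}(s_\sigma\operatorname{Re}\zeta)\qquad\text{if }s_\sigma\operatorname{Re}\zeta>-m_\sigma .$$

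(d) *On a circle with real centre, |p| attains its minimum at a real point.*

*Proof.* (a) The domain $\Delta_j$ is simply connected and symmetric about ℝ, so it meets ℝ in one interval. It therefore contains just one critical point, and the degree is two. The preimage in $\Delta_j$ of the smaller half-plane has two components. They miss ℝ and are complex conjugate.

(b) All critical values are real. So the local inverse at $r_i$ extends to either open half-plane, and then continuously to its closure. It preserves or exchanges the two half-planes according to the sign of $p'(r_i)$. Both signs occur.

(c) The extension exists as in (b). Assume $\sigma=s_\sigma=+$, and write $c=c_+$ and $\varphi=\varphi_+$. On the image under φ of the upper half-plane, $\sum_i\arg(x-r_i)$ lies in (0,π). At x = c + iy with y > 0, this sum equals

$$\pi-\arctan\frac y{r_d-c}+\sum_{i<d}\arctan\frac y{c-r_i}.$$

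This is at least π, because $\sum_{i<d}(c-r_i)^{-1}=(r_d-c)^{-1}$ and arctan is subadditive. Hence the image of φ misses the line Re x = c and lies to its right.

Since φ preserves the upper half-plane and is real on (p(c),∞), it has a Nevanlinna representation with measure supported on t ≤ p(c). The last assertion follows from $\operatorname{Re}(t-\zeta)^{-1}\ge(t-\operatorname{Re}\zeta)^{-1}$ for t < Re ζ.

(d) Take the centre to be 0. Each term $\log|re^{i\theta}-r_i|$ is a concave function of cos θ. ∎

## 3. Outer leaves and gaps

A **frame** for f is a choice of origin on the x-axis and a number R > 0 with the following properties.

- **(A1)** The polynomial p has d simple roots in (−R,R), and $c_1\le0\le c_{d-1}$, and |p(±R)| > SR.
- **(A2)** For σ = ±, we have $m_\sigma+A\gamma_{\sigma'}>BR$ and $m_\sigma+B\gamma_{\sigma''}>AR$.

A frame persists under small perturbations of (p,α,β), possibly after a small shift of the origin. In this section we fix a frame and write D = {|x| < R} and I = [−R,R].

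Since $r_1<0<r_d$, the ratio |p(x)/x| increases with |x| on each real ray |x| ≥ R. By Lemma 1(d),

$$|p(x)|>S|x|\qquad(x\in\mathbb C,\ |x|\ge R).\tag{1}$$

Considering sup |x_n| shows that every bounded solution of (E) lies in a compact subset of D. The same holds for the terms n ≥ 1 of a bounded forward solution with $x_0\in\overline D$.

**Lemma 2.** *Let $x_0\in\overline D$ and σ = ±. Put $\sigma_1=\sigma$ and $\sigma_{n+1}=\sigma_n'$. There is exactly one bounded sequence satisfying (E) for n ≥ 1 such that $x_n$ lies in the image of $\varphi_{\sigma_n}$ for all n ≥ 1. It depends holomorphically on $x_0$ and on the coefficients, and it is real when these are real.*

*Proof.* Such sequences are the fixed points of

$$\Phi(x)_n=\varphi_{\sigma_n}(\alpha x_{n+1}+\beta x_{n-1})\qquad(n\ge1)$$

in the bounded convex domain of $\ell^\infty$ defined by

$$\sup|x_n|<R,\qquad \inf(\sigma_n\operatorname{Re}x_n-\gamma_{\sigma_n})>-\eta .$$

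For small η > 0, condition (A2) keeps the arguments a definite distance from the slits, so Φ is holomorphic. By (1) and Lemma 1(c), its image is at positive distance from the boundary of the domain.

The Earle–Hamilton theorem [EH] says that such a map has a unique fixed point, which is the limit of its iterates. The margins persist under small complex changes of $x_0$ and of the coefficients. This gives holomorphic dependence. Reality follows from uniqueness. ∎

Write $x_1=u_\sigma(x_0)$. The time-reversed construction, with σ″ in place of σ′, gives $x_{-1}=v_\sigma(x_0)$. By uniqueness,

$$p(u_\sigma(x))=\alpha u_{\sigma'}(u_\sigma(x))+\beta x,\qquad p(v_\sigma(x))=\alpha x+\beta v_{\sigma''}(v_\sigma(x)).\tag{2}$$

Put $U_\sigma=\sigma u_\sigma$ and $V_\sigma=\sigma v_\sigma$. Their real parts exceed $\gamma_\sigma\ge0$.

The maps $u_\sigma$ send D into a compact subset of D, so they strictly contract its Poincaré metric. The sequence $\sigma_n$ has period at most two from n = 2 on. Hence the graph of $u_\sigma$ lies in the stable set of a point of period at most two. Likewise $\{(v_\sigma(x),x)\}$ lies in the unstable set of such a point.

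For 1 ≤ j ≤ d−1, define

$$F_j=\varepsilon_j\,(p-\alpha u_{j'}-\beta v_{j''})=\varepsilon_jp-AU_{j'}-BV_{j''}.$$

A zero $x_0$ of $F_j$ joins a forward and a backward solution into a bounded solution of (E).

**Lemma 3.** *The function $F_j$ has exactly two zeros $z_j^\pm$ in $\Delta_j\cap D$, counted with multiplicity.*

*Proof.* The function $AU_{j'}+BV_{j''}$ takes its values in the convex set E = {Re ζ > 0, |ζ| < SR}. On the boundary of $\Delta_j\cap D$, the values of $\varepsilon_jp$ lie outside E. We may therefore deform $AU_{j'}+BV_{j''}$ to a constant in E without changing the number of zeros. Now apply Lemma 1(a) and (1). ∎

We call the solutions with $x_0=z_j^\pm$ the **j-th gap orbits**. The function

$$h_j=(z_j^+-z_j^-)^2$$

is real-analytic in the coefficients. The two zeros are either real or complex conjugate, so they are real exactly when $h_j\ge0$. In that case we order them so that $z_j^-\le z_j^+$. Since $F_j<0$ at $r_j$ and $r_{j+1}$, we then have

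$$F_j(x)=\Big(\frac{h_j}4-\Big(x-\frac{z_j^-+z_j^+}2\Big)^2\Big)\,g_j(x),\qquad g_j>0\ \text{ on }[r_j,r_{j+1}].\tag{3}$$

If f is maximal, the zeros are real by (F2), and they do not depend on the frame. Indeed, the j-th gap orbits are exactly the bounded real solutions with $x_0\in[c_{j-1},c_{j+1}]$ whose other terms lie in the prescribed outer laps $\{\sigma x>\gamma_\sigma\}$. Here $c_0=-\infty$ and $c_d=\infty$. The germs of $F_j$ at $z_j^\pm$ are also independent of the frame, because the germs of $u_{j'}$ and $v_{j''}$ describe stable and unstable manifolds.

Put $Z_\sigma=u_\sigma(I)\cup v_\sigma(I)$. We call the frame **separated** if all the $z_j^\pm$ are real and

$$\max Z_-<z_1^-,\qquad z_{d-1}^+<\min Z_+ .$$

## 4. A priori structure of maximal maps

**Proposition 4.** *Every maximal map has a separated frame.*

The proof uses two lemmas.

**Lemma 5.** *If f is maximal, then after a translation p has d simple real roots.*

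*Proof.* Translate so that p has no term $x^{d-1}$. If α + β = 0, the roots of p give the fixed points of f, and (F3) applies.

Otherwise let Q = p/(α+β), with leading coefficient λ. The roots of Q(Q(x)) − x give the fixed points of f², so they are real and distinct. At infinity,

$$Q(Q(x))-x=\lambda Q(x)^d\big(1+O(x^{-(2d-1)})\big).$$

Take logarithms and expand. For k ≤ 2d−2, the k-th power sum of these d² roots equals d times the k-th power sum of the roots of Q. So the d×d Hankel matrix of the power sums of the roots of Q is positive definite. By Hermite's criterion, Q has d distinct real roots. ∎

**Lemma 6 (folds are deep).** *Let f be maximal, and let p have d simple real roots. Then for every j,*

$$|p(c_j)|\ge A\gamma_{j'}+B\gamma_{j''}.\tag{4}$$

*Further, let $\overline D$ be a closed disc with diameter $[-X_-,X_+]\supset[c_1,c_{d-1}]$ such that $p^{-1}(\alpha\overline D+\beta\overline D)\subset\overline D$. Suppose the numbers $Y_\sigma\in(\gamma_\sigma,X_\sigma]$ satisfy*

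$$P_\sigma(Y_\sigma)=AY_{\sigma'}-BX_{-\sigma''}\qquad(\sigma=\pm).\tag{5}$$

*Then*

$$|p(c_j)|\ge AY_{j'}+B\gamma_{j''}.\tag{6}$$

*Proof.* Suppose (4) fails. Take any disc $\overline D$ as in the statement; every large disc centred at 0 will do. We construct nonempty compact convex sets $\Omega_n\subset\overline D$ and continuous inverse branches of p,

$$\chi_n:\alpha\Omega_{n+1}+\beta\Omega_{n-1}\to\Omega_n\qquad(n\in\mathbb Z).$$

Let $\Pi_0$ be the closed upper half-plane, and put $\Omega_0=\overline D\cap\Pi_0$.

Let $\chi_1$ be the continuous extension of $\varphi_{j'}$ from the interior of $\beta\Pi_0$ to $\beta\Pi_0$. It maps into a closed upper or lower half-plane $\Pi_1$. Put

$$\Omega_1=\overline D\cap\Pi_1\cap\{j'\operatorname{Re}x\ge\gamma_{j'}\}.$$

For n ≥ 2, put $\Pi_n=(\beta/\alpha)\Pi_{n-2}$ and $\Omega_n=\overline D\cap\Pi_n$, and choose $\chi_n:\beta\Pi_{n-1}\to\Pi_n$ by Lemma 1(b). For all n ≥ 1 we have

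$$\alpha\Omega_{n+1}+\beta\Omega_{n-1}\subset\beta\Pi_{n-1},$$

so these branches have the required property. For n ≤ −1, make the time-reversed construction, starting with $\varphi_{j''}$.

On $\alpha\Omega_1+\beta\Omega_{-1}$ we have $\operatorname{Re}\varepsilon_j\zeta\ge A\gamma_{j'}+B\gamma_{j''}>|p(c_j)|$. So we can take $\chi_0=\psi_j$.

By the Schauder–Tychonoff theorem, the map $(x_n)\mapsto(\chi_n(\alpha x_{n+1}+\beta x_{n-1}))$ has a fixed point in $\prod\Omega_n$. This is a bounded solution of (E) with Im $x_0$ > 0, contradicting (F2).

If (6) fails, keep the choices for n ≤ 0. For n ≥ 1 use instead

$$\Omega_n=\overline D\cap\{\sigma_n\operatorname{Re}x\ge Y_{\sigma_n}\},\qquad\chi_n=\varphi_{\sigma_n},$$

where $\sigma_1=j'$ and $\sigma_{n+1}=\sigma_n'$. These have the required property by (5) and Lemma 1(c). The same contradiction follows. ∎

### Proof of Proposition 4 for d ≥ 3

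By time reversal, assume B ≤ A. Apply Lemma 5, and let $C=[c_1,c_{d-1}]$. Inequality (4) reads

$$\varepsilon_jp(c_j)\ge\max\varepsilon_j(\alpha C+\beta C).$$

This form is invariant under increasing affine changes of variable. Normalize so that C = [−1,1]. Then

$$\varepsilon_jp(c_j)\ge S\quad\text{for all }j.\tag{7}$$

In particular p still has d simple real roots, and $\gamma_\pm=1$.

**Step 1: growth on the outer laps.** Let $P=P_\sigma$. Let 1−δ be its critical point adjacent to 1, so that δ ≤ 2. Put κ = P(1−δ) − P(1), which is at least 2S by (7).

Write P′(y) = k(y)(y−1)(y−1+δ). The factor k is positive and nondecreasing on [1−δ,∞). Integrating over [1−δ,1] gives κ ≤ k(1)δ³/6. Hence, for t ≥ 0,

$$P'(1+t)\ge\tfrac34\kappa\,t(t+2),\qquad P''(1+t)\ge k(1)\delta\ge3S.$$

Integrating these inequalities gives

$$P(\tfrac94)\ge P(1-\delta)+\tfrac{169}{256}\kappa>2.3\,S,\qquad P'(y)^2\ge6S\,(P(y)+m_\sigma)\quad(y\ge1).\tag{8}$$

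**Step 2: the disc.** By (8) and Brouwer's theorem, there are $X_\pm\in(1,9/4]$ with

$$P_\sigma(X_\sigma)=AX_{\sigma'}+BX_{\sigma''}+B/20.\tag{9}$$

Let $I=[-X_-,X_+]$, with midpoint e and half-length R. We claim that the origin e and the radius R form a separated frame. We continue to compute in the present coordinate. Equations (2) and the formula for $F_j$ keep their form under translation.

Moving the origin to e subtracts (α+β)e from p. Since |e| < 1, condition (A1) follows from (7) and (9). Thus (1) holds in the shifted coordinate, and the disc with diameter I satisfies the hypothesis of Lemma 6. Condition (A2) becomes

$$m_\sigma+A>BX_{-\sigma''},\qquad m_\sigma+B>AX_{-\sigma'}.\tag{10}$$

The first inequality holds because $m_\sigma+A\ge3B$. The second needs the sharper bound (6).

**Step 3: the sharper bound.** The map

$$(Y_\sigma)\mapsto\big(P_\sigma^{-1}(AY_{\sigma'}-BX_{-\sigma''})\big)$$

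is a monotone self-map of $[1,X_+]\times[1,X_-]$. It is well defined because A − 9B/4 > −S. Its iterates from (1,1) increase to a solution of (5) with $Y_\sigma>1$. We claim that

$$A(X_\sigma-Y_\sigma)<2B.\tag{11}$$

If B > 5A/8, this follows from $X_\sigma-Y_\sigma\le5/4$.

If B ≤ 5A/8, then (5), (7) and (8) give

$$P_\sigma'(Y_\sigma)^2\ge6(A+B)(2A-\tfrac54B)>(3.4A)^2.$$

Let $\theta=\max_\sigma(X_\sigma-Y_\sigma)$. Subtract (5) from (9) and use convexity of $P_\sigma$. This gives 3.4Aθ ≤ Aθ + 4.55B, which implies (11).

By (6) and (11),

$$m_\sigma+B\ge AY_{-\sigma'}+2B>AX_{-\sigma'}.$$

So (10) holds, and we have a frame.

**Step 4: separation.** On I we have $U_\sigma>1$ and $V_\sigma>1$. By (2),

$$P_\sigma(\min_IU_\sigma)\ge A\min_IU_{\sigma'}-BX_{-\sigma''}.$$

So the iteration in Step 3 stays below $(\min_IU_\sigma)$, and $U_\sigma\ge Y_\sigma$ on I.

Let $c_j=c_\sigma$ and $z=z_j^\pm$. The equation $F_j(z)=0$ gives

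$$P_\sigma(\sigma z)\le-AY_{-\sigma'}-B.$$

On the other hand, for x ∈ I, equations (2) and (11) give

$$P_\sigma(U_\sigma(x))>A-\tfrac94B>-AY_{-\sigma'}-B,$$

$$P_\sigma(V_\sigma(x))>B-AX_{-\sigma'}>-AY_{-\sigma'}-B.$$

Since $P_\sigma$ increases on [1,∞), both $U_\sigma(x)$ and $V_\sigma(x)$ exceed σz. The frame is separated. ∎

### Proof of Proposition 4 for d = 2

Normalize so that p = x² − a, α = 1 and B ≤ 1. By (F4), a > 1 + S. So the positive root X of X² − SX = a is less than a. Every R ∈ (X,a) gives a frame with origin 0.

Let Y > 1 solve Y² − Y = a − BR. Then

$$(R-Y)(R+Y-1)=2BR+(R^2-SR-a).$$

Hence R − Y < 2B when R is close to X. Fix such an R.

By (2), the minimum μ > 0 of $U_\pm$ on I satisfies μ² ≥ a − BR + μ. Thus $U_\pm\ge Y$ on I.

Let $z=z_1^\pm$. The equation $F_1(z)=0$ gives z² < a − 1, so |z| < a − 1. For |y| ≤ |z|, equation (2) gives $V_\pm(y)^2>a-|y|>1$. Using $F_1(z)=0$ again, we obtain

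$$z^2<a-Y-B<a-R+B.$$

Now $U_\pm^2\ge Y^2>a-R+B>z^2$ on I. If $V_\sigma(x)\le|z|$ for some x ∈ I, then (2) gives $V_\sigma(x)^2>a-R+B>z^2$, a contradiction. The frame is separated. ∎

## 5. The gaps decide maximality

**Lemma 7.** *Suppose f has a separated frame. Choose points $\xi_j\in[z_j^-,z_j^+]$. Let q be a real polynomial such that deg(p+q) = d, $\varepsilon_jq(\xi_j)\ge0$ for all j, and $s_\sigma q\ge0$ on $Z_\sigma$ for σ = ±. Then the map defined by p + q is maximal.*

*More precisely, each periodic itinerary through the d components of $\mathbb R\setminus\{\xi_1,\dots,\xi_{d-1}\}$ is realized by exactly one periodic solution. These solutions satisfy*

$$\sigma x_{n+1}\le U_\sigma(x_n),\qquad\sigma x_{n-1}\le V_\sigma(x_n)\qquad(\sigma=\pm),\tag{12}$$

*where $U_\sigma$ and $V_\sigma$ are the functions attached to p.*

*Proof.* Put $\varepsilon_0=s_-$ and $\varepsilon_d=s_+$, so that the signs $\varepsilon_0,\dots,\varepsilon_d$ alternate. Fix a word $(i_n)\in\{1,\dots,d\}^{\mathbb Z/N}$. For $x\in I^{\mathbb Z/N}$ and each n, set

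$$\xi_0=\max\{u_-(x_{n-1}),v_-(x_{n+1})\},\qquad \xi_d=\min\{u_+(x_{n-1}),v_+(x_{n+1})\},$$

$$J_n=[\xi_{i_n-1},\xi_{i_n}],\qquad G_n=(p+q)(x_n)-\alpha x_{n+1}-\beta x_{n-1}.$$

Here $\xi_0$ and $\xi_d$ depend on n and x. Separation gives $\xi_0<\xi_1<\dots<\xi_d$.

Send each $x_n$ to the point of $J_n$ nearest to $x_n-\varepsilon_{i_n}G_n$. By Brouwer's theorem this map has a fixed point x. Since $x_n\in J_n$ for all n, the fixed point satisfies (12).

The definition of $F_j$ and equations (2) give three identities:

$$\varepsilon_jG_n=F_j(x_n)+\varepsilon_jq(x_n)+A\big(U_{j'}(x_n)-j'x_{n+1}\big)+B\big(V_{j''}(x_n)-j''x_{n-1}\big),\tag{13}$$

$$s_\sigma G_n=s_\sigma q(x_n)+A\big(U_{\sigma'}(x_n)-\sigma'x_{n+1}\big)\quad\text{if }x_n=u_\sigma(x_{n-1}),\tag{14}$$

$$s_\sigma G_n=s_\sigma q(x_n)+B\big(V_{\sigma''}(x_n)-\sigma''x_{n-1}\big)\quad\text{if }x_n=v_\sigma(x_{n+1}).\tag{15}$$

Together with (12), they show that $x_n=\xi_j$ implies $\varepsilon_jG_n\ge0$, for every j from 0 to d.

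If $\varepsilon_{i_n}G_n<0$, the fixed point condition forces $x_n=\xi_{i_n}$. If $\varepsilon_{i_n}G_n>0$, it forces $x_n=\xi_{i_n-1}$. Both contradict the preceding statement. Hence every $G_n$ vanishes, and x is a periodic solution for p + q.

Suppose $x_n=\xi_j$ with 1 ≤ j ≤ d−1. Every term on the right of (13) must then vanish, so $x_{n+1}=u_{j'}(x_n)$. By (14) and induction, all later terms lie in $Z_+\cup Z_-$. This contradicts periodicity.

So the $d^N$ words give $d^N$ distinct real solutions. By (F1) there are no others, and (F2) gives maximality. ∎

We draw three consequences.

**Corollary 8.** *Near a maximal map, a real map is maximal if and only if all $h_j\ge0$.*

*Proof.* Take a separated frame and perturb the map. If some $h_j<0$, there is a non-real bounded orbit. If all $h_j\ge0$, the frame is still separated by continuity. Apply Lemma 7 with q = 0. ∎

**Corollary 9.** *If f is maximal, any bounded solution with a term in $[z_j^-,z_j^+]$ is a shift of a j-th gap orbit. No bounded solution has a term in $(z_j^-,z_j^+)$.*

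*Proof.* Periodic points are dense in K, so (12) holds for all bounded solutions. Suppose $x_n\in[z_j^-,z_j^+]$. Apply (13) with q = 0. All terms on the right are nonnegative, so they all vanish. Thus $F_j(x_n)=0$, $x_{n+1}=u_{j'}(x_n)$ and $x_{n-1}=v_{j''}(x_n)$. ∎

Fix α and β. Let $\widetilde M$ be the set of all polynomials of degree d, with the chosen sign of leading coefficient, that define maximal maps.

For $p\in\widetilde M$ with a separated frame, choose a polynomial q of degree d such that

$$\varepsilon_jq>0\ \text{ on }[z_j^-,z_j^+],\qquad s_\sigma q>0\ \text{ on }Z_\sigma.\tag{16}$$

To do so, put one root between each two consecutive sets among these d+1 sets. Then q has d simple real roots and the same leading sign as p.

**Corollary 10.** *The sets $\widetilde M$ and M are connected.*

*Proof.* Let ℛ be the connected set of polynomials of degree d with d simple real roots and the chosen leading sign. For q ∈ ℛ, the polynomial tq defines a horseshoe for all large t, locally uniformly in q.

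This is the usual construction of horseshoes [DN, FM]. The recurrence is $q(x_n)=t^{-1}(\alpha x_{n+1}+\beta x_{n-1})$, so all terms of a bounded solution lie near roots of q. The contraction principle gives exactly one solution for each sequence of roots, and it is real. Hyperbolicity follows because |tq′| is large near the roots.

Given $p\in\widetilde M$, take q as in (16). By Lemma 7, $p+tq\in\widetilde M$ for all t ≥ 0. For large t, the segment from t(q + p/t) to tq also lies in $\widetilde M$. Any two elements of ℛ are joined by a compact path, and large multiples of that path lie in $\widetilde M$.

So $\widetilde M$ is connected. The set M is its continuous image under affine normalization. ∎

## 6. Tangencies

**Proposition 11.** *The orbits of tangency between stable and unstable manifolds of periodic points of a maximal map are exactly the gap orbits with $h_j=0$. These tangencies are quadratic, with splitting parameters $h_j$.*

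*Proof.* At the point $(x_0,x_1)$ of a j-th gap orbit, the stable and unstable manifolds are the graphs of $u_{j'}$ and $(p-\beta v_{j''})/\alpha$. The difference of these functions is $\pm F_j/\alpha$. So (3) gives the assertions about gap orbits. Different indices j give different orbits, since $x_0$ is the only term outside $Z_+\cup Z_-$.

Suppose there is another orbit of tangency $(x_n)$, between $W^u(O_1)$ and $W^s(O_2)$. By (F2), choose a transverse orbit in $W^u(O_2)\cap W^s(O_1)$. These two orbits, together with the orbits of $O_1$ and $O_2$, form a compact set Γ. Let $\xi_j$ be the midpoint of $[z_j^-,z_j^+]$. By Corollary 9, the coordinates of points of Γ stay a positive distance from every $\xi_j$.

After shifting the index, we may assume that the common tangent at $(x_0,x_1)$ is not vertical. Near this point, $W^s(O_2)$ and $W^u(O_1)$ are graphs of holomorphic functions u and û. The function û − u has a zero of order at least two at $x_0$. It is not identically zero, because K ⊂ ℝ².

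For complex t near $x_0$, consider a small disc in the line {x = t} through (t,u(t)). It is transverse to $W^s(O_2)$. Apply the inclination lemma at $O_2$ and then at $O_1$. For suitable arbitrarily large N, a subdisc follows Γ closely once around and is mapped by $f^N$ onto a graph close to that of û. This graph meets {x = t} once.

We thus obtain holomorphic functions $u_N$ and $\hat u_N$, converging uniformly to u and û near $x_0$, such that

$$f^N(t,u_N(t))=(t,\hat u_N(t)).$$

By Hurwitz's theorem, $\hat u_N-u_N$ has at least two zeros near $x_0$. Each zero gives a fixed point of $f^N$. A multiple zero would give a multiplier equal to 1, which (F3) excludes.

So there are two distinct periodic solutions. They are real, and they have the same itinerary with respect to the $\xi_j$. This contradicts Lemma 7. ∎

## 7. Transversality

**Proposition 12.** *At every $p\in\widetilde M$, the derivative DH is an isomorphism from the space of real polynomials of degree at most d−2 onto $\mathbb R^{d-1}$.*

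*Proof.* Fix a separated frame. Write δ for the derivative at t = 0 along the family p + tq.

**Step 1: variation of the leaves.** Let x ∈ I and $y=u_\sigma(x)$, and put $\pi=p'(y)-\alpha u_{\sigma'}'(y)$. Differentiating (2) in x gives $\pi u_\sigma'(x)=\beta$. In particular π ≠ 0.

Consider the function

$$t\mapsto s_\sigma\big(p(t)-\alpha u_{\sigma'}(t)-\beta x\big)$$

on the interval from $c_\sigma$ to σR. It is negative at $c_\sigma$ by (A2), and positive at σR by (A1). By the uniqueness in Lemma 2, its only zero is y. Hence $\sigma s_\sigma\pi>0$.

Varying p in (2) now gives

$$|\pi|\,\delta U_\sigma(x)=-s_\sigma q(y)+A\,(\delta U_{\sigma'})(y).$$

Iterate this identity along the forward solution from $x_0=x$. With $\pi_k$ the value of π at the k-th step, we get

$$A\,\delta U_\sigma(x_0)=-\sum_{n\ge1}w_n\,s_{\sigma_n}q(x_n),\qquad w_n=\prod_{k=1}^n\frac A{|\pi_k|}=\Big(\frac AB\Big)^n\Big|\frac{dx_n}{dx_0}\Big|.$$

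To justify the infinite sum, let $\lambda^s$ and $\lambda^u$ be the eigenvalues of Df² at the limiting saddle. Since $|\lambda^s\lambda^u|=(B/A)^2$, we have

$$w_{n+2}/w_n\to(A/B)^2|\lambda^s|=1/|\lambda^u|<1.$$

The functions $\delta U_\pm$ are bounded on I, so the remainder tends to zero.

The same argument applies to $V_\sigma$. Along a j-th gap orbit we obtain

$$\delta F_j(x_0)=\varepsilon_jq(x_0)+\sum_{n\ne0}w_n\,s_{\sigma_n}q(x_n),\qquad w_n>0,\quad x_n\in Z_{\sigma_n}.\tag{17}$$

**Step 2: the sign pattern.** Differentiate (3), evaluate at the two zeros, and add. The variation of the midpoint cancels, leaving

$$\delta h_j=2\sum_\pm\frac{(\delta F_j)(z_j^\pm)}{g_j(z_j^\pm)}.$$

This also holds when the two zeros coincide. By (17), $Dh_j=\mu_j+\nu_j$, where

$$\mu_j(q)=2\sum_\pm\frac{\varepsilon_j\,q(z_j^\pm)}{g_j(z_j^\pm)}$$

and $\nu_j(q)$ is a positive combination of values $s_\sigma q(y)$ with $y\in Z_\sigma$.

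If $\mu_j(q)=0$, then q has a zero in $[z_j^-,z_j^+]$. So $\mu_1,\dots,\mu_{d-1}$ are linearly independent on the polynomials of degree at most d−2. Let $L_1,\dots,L_{d-1}$ be the dual basis.

The polynomial $L_k$ has one zero in each of the d−2 intervals with j ≠ k. These are all its zeros, and they are simple. It has sign $\varepsilon_k$ on the k-th interval. Therefore it has sign $\varepsilon_{d-1}=-s_+$ on $Z_+$ and sign $\varepsilon_1=-s_-$ on $Z_-$. In this basis,

$$DH=\mathrm{Id}-T,\qquad T_{jk}=-\nu_j(L_k)\ge0 .$$

The matrix T is determined by the gap orbits and the germs of their stable and unstable manifolds. It can therefore be computed in any frame, and it is continuous on $\widetilde M$.

**Step 3: the spectral radius of T is never 1.** Suppose it is 1. By the Perron–Frobenius theorem there is a nonzero row vector λ ≥ 0 with λT = λ. Then $\Lambda=\sum_j\lambda_jDh_j$ vanishes on all polynomials of degree at most d−2.

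Translation of the variable does not change $h_j$. Replacing p by p(sx)/s divides $h_j$ by s². Hence

$$Dh_j(p'-\alpha-\beta)=0,\qquad Dh_j(xp'-p)=-2h_j\le0.$$

The first identity shows that Λ vanishes in degree at most d−1. The second then shows that Λ(q) ≤ 0 whenever q has degree d and the same leading sign as p.

But a polynomial q satisfying (16) has $Dh_j(q)>0$ for every j, so Λ(q) > 0. This is a contradiction.

**Step 4: T is small somewhere.** Take q ∈ ℛ with $c_1\le0\le c_{d-1}$, and fix R larger than the moduli of its roots. Consider p = tq as t → ∞. Dividing (E) by t does not change T, so we work with (q, α/t, β/t). The fixed R gives a frame for all large t.

The terms $x_n$ with n ≠ 0 of the gap orbits tend uniformly to $r_1$ or $r_d$. Near these points, $u_\sigma'$ and $v_\sigma'$ are bounded by Cauchy's estimate. So the $|\pi_k|$ are bounded below, and $\sum_{n\ne0}w_n=O(1/t)$.

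Moreover $F_j\to\varepsilon_jq$, so $z_j^-\to r_j$, $z_j^+\to r_{j+1}$, and the numbers $g_j(z_j^\pm)$ have positive limits. Hence $\nu_j\to0$.

The limits of the $\mu_j$ are still independent in degree at most d−2. Indeed, a polynomial annihilated by all of them either vanishes at all d roots $r_i$ or alternates in sign on them. So the $L_k$ stay bounded, and T → 0.

Since $\widetilde M$ is connected, Steps 3 and 4 show that the spectral radius of T is less than 1 everywhere on $\widetilde M$. Hence Id − T is invertible. ∎

## 8. Proof of the Theorem

Part 2 follows from Corollary 8 and Proposition 12. Part 4 follows from Proposition 11, §3 and part 2.

**Part 1.** By part 2, $H:M\to[0,\infty)^{d-1}$ is a local homeomorphism. We show that it is proper.

The set M is closed by (F1) and (F2), because the fixed points of $f^N$ vary continuously. Now let p tend to infinity in M, and put

$$\rho=\max_i|a_i|^{1/(d-i)}\to\infty .$$

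Along a subsequence, $\rho^{-d}p(\rho x)$ converges to some $\bar p\in\mathcal P$ different from $\pm x^d$. Such a polynomial has a nonzero critical value. So there are an index j and a constant c > 0 such that $|p|\ge c\rho^d$ on an interval J of length cρ around $c_j$.

The frames constructed in §4 have origin and radius of size O(ρ). Since d ≥ 2, for large ρ the interval J lies in $(r_j,r_{j+1})$ and $F_j>0$ on J. By (3), $h_j\ge c^2\rho^2\to\infty$. Thus H is proper.

A proper local homeomorphism to the orthant is a covering map. The set M is nonempty and connected by Corollary 10, and the orthant is simply connected. Therefore H is a homeomorphism onto the orthant.

**Part 3.** If some $h_j=0$, there is a tangency, so f is not hyperbolic. If all $h_j>0$, there is no tangency by Proposition 11, so f is hyperbolic by (F3).

By part 1, the hyperbolic maps in M form a connected open set. This set contains the horseshoes from the proof of Corollary 10. The set K is the maximal invariant set in a large square, so structural stability shows that the conjugacy class of f|K is constant on this open set. All these maps are therefore horseshoes. ∎

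**The corollaries.** The first assertion of Corollary A is immediate from parts 1 and 3.

For the second, a real polynomial diffeomorphism of positive entropy is conjugate, by a real polynomial diffeomorphism, to a composition of Hénon maps ([FM]; see [BS1, Proposition 1.1]). Its dynamical degree is the product of their degrees. If this number is prime, there is only one factor, and the first assertion applies.

The map in Corollary B is $H^{-1}(0)$. ∎
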